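\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\alg}{{\operatorname{alg}}}
\newcommand{\cyc}{{\operatorname{cyc}}}
\newcommand{\et}{{\operatorname{\acute{e}t}}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}{Definition}
\newtheorem{Ex}{Examples}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
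\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Integral cycles on products of elliptic curves]{The integral Tate conjecture, Abel--Jacobi maps and products of elliptic curves over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a product of elliptic curves over a finite field $k$ of characteristic $p$. We prove that a single integer $N>0$ kills the cokernel of the integral $\ell$-adic cycle map of $X$ in every codimension, for every $\ell\ne p$, over every finite extension of $k$. The same holds for Fermat hypersurfaces, and for any variety of abelian type whose Frobenius eigenvalues are cyclotomic. Consequently the $\ell$-adic Abel--Jacobi maps of $X$ over $\bar k$ are surjective in every codimension and for every $\ell\ne p$. We give applications to Griffiths groups and to motivic cohomology. The cycles are obtained by contracting the determinant of a Kloosterman sheaf with graphs of Frobenius. They are carried to $X$ by the recently proved Tate conjecture for abelian varieties.
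\end{abstract}
\maketitle

\section*{Introduction}

Fix a finite field $k$ with $q$ elements and of characteristic $p$. Write $k_r$ for its extension of degree $r$ and $F$ for the geometric Frobenius. If $X$ is a smooth projective $k$-variety and $\ell\ne p$ is a prime, there are cycle maps
\begin{equation*}\label{star}\tag{*}
CH^n(X_{k_r})\otimes\Z_\ell\to H^{2n}(X_{k_r},\Z_\ell(n)).
\end{equation*}
Following work of Soul\'e \cite{soule}, Kahn \cite{kahn} showed that they become bijective after tensoring with $\Q$ when $X$ is of abelian type and satisfies the Tate conjecture. His main example was a product of elliptic curves, for which that conjecture is due to Spie\ss\ \cite{spiess}. The Tate conjecture is now available for all abelian varieties over $k$: Milne \cite{milne99} had reduced it to the Hodge conjecture for CM abelian varieties, which is proved in the preprint \cite{openai} (see the report \cite{milne26}).

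This leaves the integral question raised at the end of \cite[\S 3]{kahn}: what is the cokernel of \eqref{star}? The target contains the finite group
\[H^1(k_r,H^{2n-1}(\bar X,\Z_\ell(n))),\]
on which the rational theory says nothing. Its order is unbounded as $r$ varies, unless $b_{2n-1}=0$, and algebraically trivial cycles usually fill only a small part of it.

The study of this group was begun by Schoen \cite{schoen95,schoen99}. Assuming the Tate conjecture in general, he proved that the Abel--Jacobi maps over $\bar k$ are surjective for $\dim X\le 4$, $p>2$ and almost all $\ell$. He obtained unconditional results for some special threefolds. Scavia and Suzuki \cite{ss} have recently proved the surjectivity of \eqref{star} for $n=2$ and $X$ the cube of the Fermat cubic curve (with $\ell>3$ in the ordinary case). They also have conditional results for one-cycles and in codimension two. Here we treat all codimensions, with no conjectural hypothesis, for the following varieties.

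\begin{Defn} A smooth projective $k$-variety $X$ is \emph{of abelian type} if the rational Chow motive of $\bar X$ lies in the thick rigid subcategory generated by abelian varieties. We write $X\in B_\cyc(k)$ if, in addition, each eigenvalue of $F$ on $H^*(\bar X,\Q_\ell)$ has a positive power lying in an abelian extension of $\Q$.
\end{Defn}

\begin{Ex} a) $B_\cyc(k)$ is stable under products. It contains every elliptic curve, since quadratic fields are abelian.\\
b) It contains the Fermat hypersurfaces of degree prime to $p$ \cite{ks}.\\
c) It contains the reductions of abelian varieties with complex multiplication by an abelian number field.
\end{Ex}

\begin{Thm}[cf.\ Th.\ \ref{main}]\label{T1} Let $X\in B_\cyc(k)$. There is an integer $N>0$ which kills the cokernel of \eqref{star} for all $n$, all $r$ and all $\ell\ne p$.
\end{Thm}

In particular, for $\ell\nmid Np$ the strong integral Tate conjecture, that is, the surjectivity of \eqref{star}, holds in every codimension over every finite extension of $k$. The content of the theorem is that $N$ does not depend on $r$. Over $\bar k$ this gives statements with no exceptional prime. Let $X\in B_\cyc(k)$ and let $\ell\neq p$ be arbitrary.

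\begin{Cor}[Cor.\ \ref{cAJ}]\label{C1} For every $n$, the Abel--Jacobi map
\[CH^n(\bar X)_{\hom}\to H^{2n-1}(\bar X,\Z_\ell(n))\otimes\Q_\ell/\Z_\ell\]
is surjective.
\end{Cor}

\begin{Cor}[Cor.\ \ref{cGriff}]\label{C2} If $E$ is an ordinary elliptic curve, the Griffiths group of $\bar E^g$ in codimension $n$ surjects onto $(\Q_\ell/\Z_\ell)^t$, where
\[t=\binom{2g}{2n-1}-2\binom gn\binom g{n-1}.\]
For $g=2n-1\ge 3$, the group $CH^n(\bar E^g)_{\hom}$ is not generated by images under correspondences of homologically trivial cycles of smaller dimension or codimension.
\end{Cor}

So the theorem cannot be reached by transporting one-cycles or cycles of codimension two.

\begin{Cor}[Cor.\ \ref{cmot}]\label{C3} Suppose that $H^*(\bar X,\Z_\ell)$ is torsion-free, as in the examples above. Then the map from motivic to \'etale cohomology
\[H^i(\bar X,\Q_\ell/\Z_\ell(n))\to H^i_\et(\bar X,\Q_\ell/\Z_\ell(n))\]
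is surjective for all $i<2n$. Every class in $H^i_\et(\bar X,\Q_\ell/\Z_\ell)$, $i>0$, is supported in codimension $\lfloor (i-1)/2\rfloor$.
\end{Cor}

The Beilinson--Lichtenbaum theorem gives this surjectivity for $i\le n$. In characteristic zero, Corollary \ref{C3} already fails for $i=3$ and products of three elliptic curves, by the method of Bloch and Esnault \cite{be}.

\medskip

The proof starts from Schoen's idea \cite{schoen95,schoen98,schoen99}. In a suitable pencil, closed fibres carry Tate classes for reasons of parity, and Chebotarev's theorem controls their Abel--Jacobi invariants. The obstacle is that these classes are not known to be algebraic. The fibres have no reason to be dominated by abelian varieties, so \cite{openai} does not apply to them.

We overcome this with three ingredients. First, one algebraic tensor of odd degree on the generic fibre produces cycles on all closed fibres, with bounded denominators. Second, for a Kloosterman pencil the determinant is such a tensor: it is carried by a flag variety lying at infinity. Third, every Frobenius eigenvalue of odd weight of $X$ occurs, up to a Tate twist and a root of unity, in the total space of a Kloosterman pencil with the required symmetry. The Tate conjecture for abelian varieties then connects these total spaces with $X$.

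The three ingredients occupy \S\ref{s1}, \S\S\ref{s2}--\ref{s3} and \S\ref{s4}; none of them uses \cite{openai}. Theorem \ref{T1} is proved in \S\ref{s5} and the corollaries in \S\ref{s6}. In \S\ref{s7} we say what remains open. The appendix contains a lemma on linear groups.

Several debts should be recorded. The formula for the invariant of a vertical cycle used in \S\ref{s1} is a variant of one in \cite{ss}. The variety of \S\ref{s2} is a space of Hecke modifications of the kind used by Heinloth, Ng\^o and Yun \cite{hny}, and the vanishing along its boundary is modelled on their cleanness argument. The resulting cycles are analogous to those of Xiao and Zhu on Shimura varieties \cite{xz}. The function studied in the appendix is a form of Margulis's invariant of an affine transformation \cite{margulis}. All facts about Kloosterman sheaves are due to Deligne \cite{deligne} and Katz \cite{gkm}.

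\section{Cycles in the fibres of a pencil}\label{s1}

Let $X$ be smooth, projective and equidimensional over $k$. Let $\sO$ be the ring of integers of a finite extension of $\Q_\ell$, and put $T=T^n(X)=H^{2n-1}(\bar X,\sO(n))$. The Hochschild--Serre spectral sequence gives
\begin{equation}\label{hs}
0\to T/(F^r-1)T\xrightarrow{\partial_r}H^{2n}(X_{k_r},\sO(n))\to H^{2n}(\bar X,\sO(n))^{F^r}\to 0 .
\end{equation}
The group on the left is finite, by the Weil conjectures.

\begin{defn} Let $I_r\subset T$ be the submodule of those $x$ for which $\partial_r(x)$ is the class of an element of $CH^n(X_{k_r})\otimes\sO$. Put $T_\alg=\bigcap_r I_r$.
\end{defn}

Corestriction sends $\partial_{rs}(x)$ to $\partial_r(x)$, so $I_{rs}\subset I_r$. Hence $T_\alg$ does not change when $k$ is replaced by a finite extension, and we shall make such replacements freely. It follows also that the modules $T_\alg$ are respected by correspondences over $\bar k$ with coefficients in $\sO$. Their formation commutes with finite extension of $\sO$.

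Suppose now that $\dim X=d=2m+1$, and take $n=m+1$. Let $B$ be a smooth geometrically connected curve over $k$, with geometric generic point $\bar\eta$, and put $\Gamma=\pi_1(\bar B,\bar\eta)$. Consider morphisms
\[B\xleftarrow{\ f\ }Y\xrightarrow{\ g\ }X,\]
where $f$ is smooth and projective of pure relative dimension $2m$. Its fibres may be disconnected. The module $H=H^{2m}(Y_{\bar\eta},\sO(m))$ carries the intersection form $\langle\ ,\ \rangle$, which is invariant under $\pi_1(B)$.

For $\epsilon\in H^{\otimes d}$ and $\gamma\in\pi_1(B)$, let $\zeta_\epsilon(\gamma)\in H$ be the image of $\epsilon$ under
\begin{equation}\label{contr}
x_0\otimes x_1\otimes y_1\otimes\dots\otimes x_m\otimes y_m\mapsto\Big(\prod_{j=1}^m\langle x_j,\gamma y_j\rangle\Big)x_0 .
\end{equation}
This map commutes with $\gamma$. Thus $\gamma$ fixes $\zeta_\epsilon(\gamma)$ whenever it fixes $\epsilon$.

\begin{prop}\label{crit} Let $\epsilon\in H^{\otimes d}$ and $\omega\in H^d(\bar X,\sO(m))$. Assume:
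\begin{enumerate}
\item[(i)] the K\"unneth image of $\epsilon$ is the class on $Y_{\bar\eta}^d$ of a cycle $\mathcal Z$, with coefficients in $\sO$, on the $d$-th fibre power of $Y$ over $B$;
\item[(ii)] $g^*\omega$ vanishes on $Y_{\bar\eta}$;
\item[(iii)] some self-correspondence $\pi$ of $X$ satisfies $\pi^*\omega=\omega$ and $\pi_*H^{d+1}(\bar X,\sO)=0$.
\end{enumerate}
Let $c:\Gamma\to H$ be a cocycle representing the class defined by $g^*\omega$ in the Leray spectral sequence of $f$. Then, for every $\gamma\in\Gamma$, there is $x\in T_\alg$ with
\[\langle\omega,x\rangle=\langle c(\gamma),\zeta_\epsilon(\gamma)\rangle .\]
\end{prop}

\begin{proof} Call the right side $\kappa$. By compactness of $T$, it is enough to find, for given $r$ and $\nu$, an $x\in I_r$ with $\langle\omega,x\rangle\equiv\kappa\bmod\ell^\nu$. Put $\Lambda=\sO/\ell^\nu$. After replacing $r$ by a multiple, the reduction of $\omega$ is fixed by $F^r$, so it lifts to $\omega'\in H^d(X_{k_r},\Lambda(m))$. The class $\tilde\omega=\pi^*\omega'$ is another lift.

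For an $m$-cycle $z$ on $X_{k_r}$ with coefficients in $\sO$, let $\int_z\tilde\omega\in\Lambda$ be the trace of $\cl(z)\cup\tilde\omega\in H^{2d+1}(X_{k_r},\Lambda(d))$. By (iii), $\cl(\pi_*z)=\partial_r(x)$ for some $x\in I_r$, and
\[\int_z\tilde\omega=\int_{\pi_*z}\omega'=\pm\langle\omega,x\rangle\bmod\ell^\nu .\]
So we need a cycle $z$ with $\int_z\tilde\omega=\pm\kappa$.

By (ii), $g^*\tilde\omega$ vanishes on the geometric fibres of $f$. It therefore defines a class in $H^1(B_{k_r},R^{2m}f_*\Lambda(m))$, which we represent by a continuous cocycle $\tilde c$ on $\pi_1(B_{k_r})$. The K\"unneth map is injective, so (i) shows that $\pi_1(B)$ fixes $\epsilon$. The function
\[\Phi(\sigma)=\langle\tilde c(\sigma),\zeta_\epsilon(\sigma)\rangle\in\Lambda\]
is locally constant on $\pi_1(B_{k_r})$. It is unchanged when a coboundary is added to $\tilde c$, because $\sigma$ fixes $\zeta_\epsilon(\sigma)$. Hence $\Phi(\gamma)=\kappa\bmod\ell^\nu$. By Chebotarev's theorem there are a closed point $b\in B_{k_r}$ and a geometric Frobenius element $F_b$ at $b$ such that $\Phi(F_b)=\Phi(\gamma)$.

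Let $Q=|k(b)|$, and let $\Psi\subset Y_b\times Y_b$ be the graph of the $Q$-power Frobenius endomorphism. The integral of $x\otimes y\in H\otimes H$ over $\Psi$ is $Q^m\langle x,F_by\rangle$. Since $Q$ is a unit of $\sO$, we may form
\[z_b=Q^{-m^2}\,\mathrm{pr}_{0*}\big(\mathcal Z_b\cdot(Y_b\times\Psi^m)\big)\in CH_m(Y_b)\otimes\sO .\]
Its geometric class is $\zeta_\epsilon(F_b)$. The restriction of $g^*\tilde\omega$ to $Y_b$ is the image of $\tilde c(F_b)$ under the Hochschild--Serre map for $k(b)$. Trace maps are compatible with push-forward, including along finite extensions of the constant field. Therefore
\[\int_{g_*z_b}\tilde\omega=\int_{z_b}g^*\tilde\omega=\pm\Phi(F_b)=\pm\kappa\bmod\ell^\nu.\qedhere\]
\end{proof}

\section{A flag variety at infinity}\label{s2}

Let $\Omega$ be an algebraically closed field of characteristic $p$, let $t\in\Omega^*$, and let $d\ge3$ be odd. The index $i$ runs through $\Z/d$. Put $\TT_t=\{u\in\G_m^d\mid\prod_i u_i=t\}$, and define
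\[\Sigma:\TT_t^d\to\A^1\times\G_m^d,\qquad (u^{(1)},\dots,u^{(d)})\mapsto\Big(\sum_{i,j}u_i^{(j)},\ \big(\prod_j u_i^{(j)}\big)_i\Big).\]
Let $\sL_\psi$ be the Artin--Schreier sheaf of a nontrivial character $\psi:\F_p\to\sO^*$.

\begin{prop}\label{flag} There are a smooth connected projective variety $\overline W$, dense open subsets $\TT_t^d\subset W\subset\overline W$, and a smooth connected projective subvariety $Z\subset W$ of half the dimension, all independent of $\sO$, such that:
\begin{enumerate}
\item[(i)] $\Sigma$ extends to $W$ and is constant on $Z$;
\item[(ii)] the self-intersection number of $Z$ is $\pm d!$;
\item[(iii)] $H^*_c(W-\TT_t^d,\Sigma^*(\sL_\psi\boxtimes\mathcal K))=0$ for every lisse sheaf $\mathcal K$ on $\G_m^d$.
\end{enumerate}
\end{prop}

\begin{proof} In five steps.

1) \emph{Chains of modules.} Let $L_0=\bigoplus_i\Omega[\sigma]v_i$. Grade it by $\Z/d$, giving $\sigma$ weight $1$ and $v_i$ weight $i$. The word ``degree'' will refer to the degree in $\sigma$. Put $\varpi=1+t\sigma^d$. Let $\overline W$ parametrize the chains of graded submodules
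\[L_0\supset L_1\supset\dots\supset L_d,\qquad \varpi L_{j-1}\subset L_j,\quad\dim_\Omega L_{j-1}/L_j=d .\]
Since $\sigma$ is invertible on $L_{j-1}/\varpi L_{j-1}$, choosing $L_j$ amounts to choosing a hyperplane in the weight $0$ part of this quotient, which has dimension $d$. So $\overline W$ is an iterated $\mathbf P^{d-1}$-bundle, of dimension $d(d-1)$.

2) \emph{Reduced bases.} We claim that $L_j$ has a basis of the form
\begin{equation}\label{basis}
f_i=v_i+a_{i,1}\sigma v_{i-1}+\dots+a_{i,\delta_i}\sigma^{\delta_i}v_{i-\delta_i},\qquad a_{i,\delta_i}\ne0,
\end{equation}
where $i\mapsto i-\delta_i$ is a permutation of $\Z/d$ and $\sum\delta_i=dj$. (If $\delta_i=0$ this means $f_i=v_i$.)

Indeed, the leading term of a homogeneous element is a multiple of some $\sigma^\delta v_h$. For each $h$, choose such an element of $L_j$ with $\delta$ minimal; this is possible since $\varpi^jv_h\in L_j$. By division, these $d$ elements generate $L_j$. Their leading coefficients are independent, so they form a basis, and their degrees add up to the colength $dj$. As $\sigma$ is invertible on $L_0/L_j$, their constant terms form a basis of $L_0/\sigma L_0$. Renumbering and rescaling gives \eqref{basis}. Independence of the leading coefficients also gives
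\begin{equation}\label{deg}
\deg\Big(\sum_i P_if_i\Big)=\max_i(\deg P_i+\delta_i)\qquad(P_i\in\Omega[\sigma]).
\end{equation}

Call $L_j$ \emph{generic} if it has no nonzero element of degree $<j$. This is an open condition, and it means that all $\delta_i$ equal $j$. The basis \eqref{basis} is then unique and varies algebraically with $L_j$. We denote it by $(f_i^{(j)})$.

3) \emph{The open subsets.} Let $W$ be the locus where $L_d$ is generic. Using the basis of $L_d$, define $\Sigma=(\sum_ia_{i,1},(a_{i,d})_i)$ on $W$.

If $L_{j-1}$ and $L_j$ are both generic, then \eqref{deg} and homogeneity show that
\[f_i^{(j)}=f_i^{(j-1)}+u^{(j)}_{i-j}\,\sigma f^{(j-1)}_{i-1}\]
for some scalars $u_i^{(j)}$. For any scalars, the quotient of $L_{j-1}$ by these elements is $\Omega[\sigma]/(1+\sigma^d\prod_iu_i^{(j)})$, because $d$ is odd. So the generic choices of $L_j$ correspond exactly to the points $u^{(j)}\in\TT_t$. This identifies $\TT_t^d$ with the locus where all $L_j$ are generic. The recursion shows that the two definitions of $\Sigma$ agree there.

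4) \emph{The subvariety $Z$.} Let $Z$ be the locus $L_d=\varpi L_0$. It is the variety of complete flags in the weight $0$ part of $L_0/\varpi L_0$, of dimension $d(d-1)/2$. On $Z$ we have $f_i^{(d)}=\varpi v_i$, so $Z\subset W$ and $\Sigma=(0,(t,\dots,t))$. This proves (i).

Let $\Lambda_j$ be the weight $0$ part of $L_j$, and $Q_j$ the line bundle $\Lambda_{j-1}/\Lambda_j$. The tangent bundle of $\overline W$ has class $\sum_j\Hom(\Lambda_j/\varpi\Lambda_{j-1},Q_j)$ in $K_0$. On $Z$, the inclusions $\Lambda_j\supset\varpi\Lambda_0\supset\varpi\Lambda_{j-1}$ turn this into $\sum_{h\ne j}\Hom(Q_h,Q_j)$. The terms with $h>j$ give the tangent bundle of $Z$. So the normal bundle has the same class as the cotangent bundle. The Euler characteristic of $Z$ is $d!$, whence (ii).

5) \emph{The boundary.} Stratify $W-\TT_t^d$ by the least $j$ for which $L_j$ is not generic. Project the stratum to the variety of chains $(L_1,\dots,L_j)$. By proper base change it is enough to prove the vanishing on each geometric fibre $S$ of this projection.

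Choose a basis \eqref{basis} of $L_j$. The $\delta_i$ are not all equal, so $\delta_i>\delta_{i-1}$ for some $i$. We cannot have $\delta_i=\delta_{i-1}+1$, since $h\mapsto h-\delta_h$ is injective. Thus $\delta_i\ge\delta_{i-1}+2$. For $a\in\G_a$, consider the graded automorphism of $L_j$
\[\phi_a\Big(\sum_hP_hf_h\Big)=\sum_hP_hf_h+aP_i\,\sigma f_{i-1}.\]
It preserves the constant term of every element and, by \eqref{deg}, the leading term. So it carries a generic $L_d\subset L_j$ to a generic one, and the basis \eqref{basis} to the basis \eqref{basis}. Applying it to $L_{j+1},\dots,L_d$ defines an action of $\G_a$ on $S$ which fixes the functions $a_{h,d}$.

In the expansion of $f_h^{(d)}$, the constant $P_i(0)$ is $1$ if $h=i$ and $0$ otherwise. Hence $\phi_a$ adds $a$ to $\sum_ha_{h,1}$. It follows that $S\simeq\A^1\times S_0$, the sheaf being the external product of $\sL_\psi$ with a sheaf on $S_0$. Since $H_c^*(\A^1,\sL_\psi)=0$, we obtain (iii).
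\end{proof}

\section{Kloosterman pencils}\label{s3}

Fix a valuation $v$ of $\bar\Q$ above $p$. It identifies $\bar k^*$ with the group of roots of unity of order prime to $p$. So each $a\in\Z_{(p)}/\Z$ defines a Kummer sheaf $\sL_a$ on $\G_m$, over a large enough $k$, and $\sL_a\otimes\sL_b=\sL_{a+b}$. The cohomology $H^*_c(\bar\G_m,\sL_\psi\otimes\sL_a)$ is free of rank one and sits in degree $1$. Frobenius acts on it by a Gauss sum $g(a)$.

\begin{defn}\label{adm} An \emph{admissible datum} consists of an odd prime $M\ne p$, a prime $d=2m+1\ge11$ different from $M$, and a family $(s_i)_{i\in\Z/d}$ in $\Z_{(p)}/\Z$. With $\rho=1/M$, we require that $s_0=0$, that $s_{-i}=-s_i$ and $s_i+\rho\ne0$ for all $i$, and that the $s_i$ be neither all equal nor all distinct.
\end{defn}

Fix such a datum. Let $e$ be a common denominator of $\rho$ and the $s_i$, prime to $p$, and assume $\mu_{2e}\subset k$. Put $R=\Z[\mu_{ep}]$. In this section $\lambda\mid\ell$ is a prime of $R$ not dividing $p$, and $\sO=R_\lambda$ has fraction field $E_\lambda$ and residue field $\F_\lambda$.

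Let $C$ be the smooth projective model of $y^p-y=x^e$, and $X=C^d$. The open subset $U\subset X$ where all $x_i\ne0,\infty$ is an \'etale Galois cover of $\TT=\G_m^d$ by $u_i=x_i^e$. Its group is $\Delta=(\mu_e\times\F_p)^d$.

Recall that $H^1(\bar C,E_\lambda)$ is the sum of the lines $H^1_c(\bar\G_m,\sL_{\psi'}\otimes\sL_a)$, where $\psi'\neq1$ and $0\ne a\in\frac1e\Z/\Z$. Hence
\begin{equation}\label{line}
\bigotimes_iH^1_c(\bar\G_m,\sL_\psi\otimes\sL_{s_i+\rho})\otimes E_\lambda
\end{equation}
is a full eigenspace of $\Delta$ in $H^*(\bar X,E_\lambda)$. Let $\bp\in R[\Delta]$ be $|\Delta|$ times the projector onto the line Poincar\'e dual to it. With $T=T^{m+1}(X)$, Frobenius acts on the rank one module $\bp T$ by
\begin{equation}\label{eig}
q^m\Big/\prod_ig(s_i+\rho).
\end{equation}

\begin{thm}\label{gauss} There is an integer $N>0$ such that $N\bp T\subset T_\alg$ for all $\lambda\nmid p$.
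\end{thm}

The proof takes the rest of the section.

\subsection*{The local system}
Let $\sL=\bigotimes_i(\sL_\psi\otimes\sL_{s_i})(u_i)$, a sheaf on $\TT$ which is trivialized on $U$. Let $t=\prod u_i:\TT\to\G_m$. We use the following results \cite[4.1.1, 5.1, 7.4.1]{gkm}.
\begin{itemize}
\item $Rt_!\sL=\Kl[-2m]$, where $\Kl$ is lisse and free of rank $d$ over $\sO$. The map $Rt_!\sL\to Rt_*\sL$ is an isomorphism.
\item At $\infty$, all breaks of $\Kl$ equal $1/d$.
\item At $0$, $\Kl$ is tame. The characters of inertia occurring in $\Kl\otimes E_\lambda$ are the $\sL_{s_i}$, counted with multiplicity.
\end{itemize}

Let $B'=\G_m$ be the cover $\tau^M=t$, and put $\TT'=\TT\times_{\G_m}B'$. The function $\tau=(\prod x_i)^{e/M}$ makes $U$ a finite \'etale cover of $\TT'$. Put $B_0=B'/\{\pm1\}$, so that $B_0=B'$ if $p=2$. Let $\bar\eta$ be a geometric generic point of $B_0$, choose a point of $B'$ above it, and set
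\[\VV=H_c^{2m}(\TT'_{\bar\eta},\sL(m)),\qquad V=H^{2m}_c(\TT_t,\sL(m)).\]
Here $\TT_t$ is the component of $\TT'_{\bar\eta}$ above the chosen point. The $\pi_1(\bar B_0)$-module $\VV$ is induced from the $\pi_1(\bar B')$-module $V$.

Choose $\xi\in k$ with $\xi^{e/M}=-1$. The automorphism
\[\iota:(x_i,y_i)_i\mapsto(\xi x_{-i},-y_{-i})_i\]
of $U$ covers $(u_i,\tau)\mapsto(-u_{-i},-\tau)$, so it is an automorphism over $B_0$. It inverts the character of $\Delta$ defining $\sL$, and thus identifies $\iota^*\sL$ with $\sL^{-1}$. Consequently
\[\beta(x,y)=\int_{\TT'_{\bar\eta}}x\cup\iota^*y\]
is an invariant bilinear form on $\VV$. It is perfect, by Poincar\'e duality and the isomorphism $Rt_!\sL\simeq Rt_*\sL$. If $p\ne2$, then $V$ is isotropic, because $\iota$ exchanges the two components of $\TT'_{\bar\eta}$.

Let $\omega_0$ be a generator of
\[H^d_c(\bar\TT,\sL\otimes t^*\sL_\rho)(m)=H^1_c(\bar\G_m,\Kl\otimes\sL_\rho)(m).\]
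Pulling it back to $U$ and extending by zero gives $\omega\in H^d(\bar X,\sO(m))$, which lies in the line \eqref{line}. Pulling it back to $\TT'$, where $\sL_\rho$ is trivial, gives a class in $H^1_c(\bar B_0,\VV)$. Let $c$ be a cocycle representing its image in $H^1(\pi_1(\bar B_0),\VV)$.

\begin{lemma}\label{hyp} The following hold after tensoring with $E_\lambda$, and also with $\F_\lambda$ if $\ell\nmid 2e$.
\begin{enumerate}
\item[(i)] $V$ and $\VV$ are absolutely irreducible.
\item[(ii)] $\pi_1(\bar B')$ acts trivially on $\det V$.
\item[(iii)] Some element of $\pi_1(\bar B')$ acts on $V$ as a nontrivial unipotent with more than one Jordan block.
\item[(iv)] $c$ is not a coboundary.
\end{enumerate}
\end{lemma}

\begin{proof} (i) All breaks of $V$ at $\infty$ equal $M/d$. Swan conductors are integers, so $V$ is absolutely irreducible. Suppose $p\ne2$. Wild inertia at $\infty$ acts on $V$ through a finite $p$-group, without invariants. Such a group has no nontrivial self-dual irreducible representation, and $d$ is odd; so $V\not\simeq V^\vee$. Since $\beta$ identifies the other summand of $\VV$ with $V^\vee$, the induced module is absolutely irreducible.

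(ii) The break of $\det\Kl$ at $\infty$ is an integer $\le1/d$. So $\det\Kl$ is tame on $\G_m$, and it is geometrically $\sL_{\sum s_i}=\sL_0$.

(iii) For $s\in\frac1e\Z/\Z$, the inertia invariants at $0$ of $\Kl\otimes\sL_{-s}$ inject into the line $H^1_c(\bar\G_m,\Kl\otimes\sL_{-s})$. So there is one Jordan block for each distinct $s_i$, of size equal to its multiplicity. The $e$-th power of a generator of tame inertia has the required form.

(iv) The sheaf $\Kl\otimes\sL_\rho$ has no inertia invariants at $0$ or $\infty$. So its $H^1_c$ injects into its $H^1$. Pull-back to $B'$ is injective because $M$ is invertible, and $H^1(\bar B',V)=H^1(\bar B_0,\VV)$.
\end{proof}

\subsection*{A projective model}
The generic fibre of $U\to B_0$ is smooth and irreducible. Apply de Jong's theorem \cite{dJ} to its closure in $X$, over the perfect closure of $k(B_0)$, and spread out. We obtain an open subset $B$ of a finite radicial cover of $B_0$, a smooth projective $f:Y\to B$ with $Y$ irreducible, and a morphism $g:Y\to X$. If $Y^\circ=g^{-1}(U)$, the induced map $Y^\circ\to U\times_{B_0}B$ is proper, surjective and generically finite. None of this depends on $\lambda$.

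We use the notation $\Gamma$ and $H$ of \S\ref{s1}. The group $\Gamma$ surjects onto $\pi_1(\bar B_0)$. Let $\Gamma'$ be the inverse image of $\pi_1(\bar B')$.

Pull-back to $Y^\circ$ by $g$, respectively by $\iota\circ g$, followed by extension by zero, defines $\Gamma$-equivariant maps $j,j':\VV\to H$. If $D$ is the degree of $Y^\circ_{\bar\eta}$ over $\TT'_{\bar\eta}$, then
\begin{equation}\label{pair}
\langle jx,j'y\rangle=D\,\beta(x,y).
\end{equation}
In particular $j$ and $j'$ are injective, and remain so over $E_\lambda$. By functoriality of the Leray spectral sequence, $g^*\omega$ vanishes on $Y_{\bar\eta}$ and defines the class of the cocycle $j\circ c$. Put
\[J=j'\otimes(j\otimes j')^{\otimes m}:\VV^{\otimes d}\to H^{\otimes d}.\]

\subsection*{The odd tensor}
Apply Proposition \ref{flag} over the field of $\bar\eta$. The sheaf $\sL^{\boxtimes d}$ on $\TT_t^d$ is the restriction of $\sL_W=\Sigma^*(\sL_\psi\boxtimes(\boxtimes_i\sL_{s_i}))$. By (iii) of that proposition,
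\[V^{\otimes d}=H_c^{2md}(\TT_t^d,\sL^{\boxtimes d}(md))\xrightarrow{\ \sim\ }H_c^{2md}(W,\sL_W(md)).\]
The subvariety $Z$ is proper of codimension $md$, and $\sL_W$ is constant on it. A trivialization of $\sL_W|_Z$ therefore has a Gysin image in the group on the right. Let $\epsilon_0\in V^{\otimes d}$ be the corresponding tensor. Restriction to $Z$ sends it to $\pm d!$. Hence $\epsilon_0\ne0$, and $\epsilon_0\not\equiv0\bmod\lambda$ if $\ell>d$.

\begin{lemma}\label{algb} There are an integer $D_1>0$ and finitely many subvarieties of $Y_{\bar\eta}^d$, independent of $\lambda$, such that $D_1J(\epsilon_0)$ is an $\sO$-linear combination of their classes.
\end{lemma}

\begin{proof} We argue on each connected component $P$ of $Y^d_{\bar\eta}$. Put $P^\circ=P\cap(Y^\circ_{\bar\eta})^d$. The class $J(\epsilon_0)|_P$ is obtained by pull-back along a proper map $\phi:P^\circ\to(\TT'_{\bar\eta})^d$, a trivialization of $\phi^*\sL^{\boxtimes d}$, and extension by zero. It is zero unless $\phi$ lands in the component $\TT_t^d$, so assume that it does.

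Choose an alteration $P'\to P$, with $P'$ smooth, projective and connected, such that $\phi$ extends to $\phi':P'\to\overline W$. The inverse image of $P^\circ$ is proper over $\TT_t^d$ and dense in $\phi'^{-1}(\TT_t^d)$, so the two are equal. The trivialization extends from this open set to the smooth variety $\phi'^{-1}(W)$, on which $\phi'^*\sL_W$ is lisse.

It follows that the pull-back of $J(\epsilon_0)$ to $P'$ is the extension by zero of the pull-back of the Gysin class of $Z$ to $\phi'^{-1}(W)$. That is the class of the refined pull-back of the cycle $Z$, multiplied on each connected component of $\phi'^{-1}(Z)$ by the unit comparing the two trivializations. Pushing forward to $P$ gives the assertion for $\deg(P'/P)\,J(\epsilon_0)|_P$.
\end{proof}

\subsection*{End of the proof of Theorem \ref{gauss}}
By Lemma \ref{algb} and the injectivity of $J\otimes E_\lambda$, an open subgroup of $\Gamma'$ fixes $\epsilon_0$. Lemmas \ref{hyp} and \ref{lin} a) show that $\epsilon_0$ is alternating. So it is fixed by all of $\Gamma'$, and
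\[\epsilon_1=\sum_{\gamma\in\Gamma/\Gamma'}\gamma\epsilon_0\in\VV^{\otimes d}\]
is fixed by $\Gamma$. Let $\zeta(\gamma)\in\VV$ be its contraction \eqref{contr} with respect to $\beta$.

The subvarieties of Lemma \ref{algb} and their conjugates are defined over a finite normal extension of $\bar k(B)$. Taking the norm to $\bar k(B)$ multiplies a $\Gamma$-invariant class by the degree. Enlarge $k$ so that the norms are defined over $k(B)$, and take their closures. We find an integer $D_2>0$, independent of $\lambda$, such that $\epsilon=D_2J(\epsilon_1)$ satisfies condition (i) of Proposition \ref{crit}. Condition (ii) was checked above. For (iii), take the $d$-th tensor power of the projector $[\mathrm{diag}]-[o\times C]-[C\times o]$, where $o\in C(k)$.

By Proposition \ref{crit} and \eqref{pair}, the ideal $\langle\omega,T_\alg\rangle$ contains
\[D_2D^{m+1}\beta(c(\gamma),\zeta(\gamma))\qquad\text{for all }\gamma\in\Gamma .\]
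By Lemma \ref{lin} b), this ideal is nonzero for every $\lambda$. By Corollary \ref{modl}, it is the unit ideal for almost all $\lambda$. So it contains an integer $N'>0$ independent of $\lambda$.

Choose $x\in T_\alg$ with $\langle\omega,x\rangle=N'$. Then $\bp x\in T_\alg$ and $\langle\omega,\bp x\rangle=|\Delta|N'$. The module $\bp T$ is free of rank one, and $\langle\omega,-\rangle$ is integral on it. Hence $|\Delta|N'\,\bp T\subset\sO\,\bp x\subset T_\alg$.\qed

\section{Weil numbers and Gauss sums}\label{s4}

A Weil $q$-number of weight $w$ is an algebraic number $\mu$ which is a unit outside $p$ and has all archimedean absolute values equal to $q^{w/2}$. Attach to it the function
\[[\mu]:\operatorname{Gal}(\bar\Q/\Q)\to\Q,\qquad\sigma\mapsto v(\sigma\mu)/v(q)-w/2 .\]
This is additive in $\mu$, and is unchanged when $(\mu,q)$ is replaced by $(\mu^r,q^r)$. By Kronecker's theorem, $w$ and $[\mu]$ determine $\mu$ up to a root of unity.

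If a power of $\mu$ lies in an abelian field, then $[\mu]$ factors through the Galois group of that field modulo the decomposition group at $p$. So it is an odd function on $(\Z/e_0)^*/\langle p\rangle$ for some $e_0$ prime to $p$. Call such a $\Q$-valued function \emph{cyclotomic}.

Let $\mathbf B$ be the function on $\Q/\Z$ with $\mathbf B(0)=0$ and $\mathbf B(x)=x-\frac12$ for $0<x<1$. For $a\in\Z_{(p)}/\Z$ with $p^fa=a$, put
\[\bg(a)(\sigma)=\frac1f\sum_{j=0}^{f-1}\mathbf B(\sigma p^ja).\]
Stickelberger's theorem says that $[g(a)]=\bg(a)$, for the appropriate sign convention in the definition of $\sL_a$, which we adopt. For $h$ prime to $p$ we have
\begin{equation}\label{rel}
\bg(-a)=-\bg(a),\qquad\bg(pa)=\bg(a),\qquad\sum_{hb=a}\bg(b)=\bg(a).
\end{equation}

It is classical that Jacobi sums generate a subgroup of finite index in the Weil numbers of a cyclotomic field (see \cite[\S 8]{oy}). We need to remove this index, and to use only parameters which are symmetric about $\rho$.

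\begin{prop}\label{weil} Every cyclotomic function $\theta$ equals $\sum_i\bg(s_i+\rho)$ for some admissible datum.
\end{prop}

\begin{proof} In four steps.

1) The functions $\sigma\mapsto\mathbf B(\sigma a)$, for $a\in\frac1{e_0}\Z/\Z$, span the odd functions on $(\Z/e_0)^*$. Indeed, their span is stable under translation, and it is not orthogonal to any odd character $\chi$: take for $a$ the inverse of the conductor and use $B_{1,\chi}\ne0$. Averaging over $\langle p\rangle$, we find $h>0$ such that $h\theta$ is an integral combination of these $\bg(a)$.

Choose a prime $M\nmid 2pe_0h$ and put $\rho=1/M$. Let $S$ be the complement of $\Z\rho$ in $\Z_{(p)}/\Z$. Put
\[\bd(s)=\bg(s+\rho)+\bg(-s+\rho)=\bg(s+\rho)-\bg(s-\rho).\]
Let $\mathcal P$ be the set of finite sums of functions $\bd(s)$ with $s\in S$. It is a group, because $\sum_{j\bmod M}\bd(s+j\rho)=0$.

2) \emph{Both $\theta$ and $\bg(\rho)$ have a multiple in $\mathcal P$ by an integer prime to $M$.} For $a\in S$ we have $\bg(a+2\rho)-\bg(a)\in\mathcal P$. As $M$ is odd, \eqref{rel} gives $\bg(Ma)\equiv M\bg(a)\bmod\mathcal P$. Choose $c>0$ with $M^c\equiv1\bmod e_0$. Then $(M^c-1)\bg(a)\in\mathcal P$ for all $a\in\frac1{e_0}\Z/\Z$. So $h(M^c-1)\theta\in\mathcal P$.

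Next let $s\in\Z_{(p)}/\Z$ have order $o$, and let $r\ne p$ be a prime with $r\equiv-1\bmod Mo$. The solutions of $rb=-s$ are the $s+j/r$. By \eqref{rel}, the sum of $\bd(b)$ over them is $-\bd(s)$. Hence
\begin{equation}\label{two}
-2\bd(s)=\sum_{j=1}^{r-1}\bd(s+j/r),
\end{equation}
and all the arguments on the right lie in $S$. For $s=0$ this gives $4\bg(\rho)\in\mathcal P$.

3) \emph{$\mathcal P$ is divisible by every prime $\ell\ne M$, including $\ell=p$.} Let $s\in S$ have order $o$. Let $Q>1$ be a power of $p$ with $Q\equiv1\bmod Mo$. Then $\bd(Qb)=\bd(b)$ for all $b$.

Suppose that $\ell\mid o$. If $\ell^\nu\equiv1\bmod M$, then \eqref{rel} gives $\bd(s)=\sum_{\ell^\nu b=s}\bd(b)$. These $b$ lie in $S$, have order divisible by $\ell^{\nu+1}$, and are permuted by $Q$. For large $\nu$, all the orbits have length divisible by $\ell$. So $\bd(s)\in\ell\mathcal P$.

Suppose that $\ell\nmid o$, and let $\nu\ge2$. The number $p^{1/\ell^2}$ lies in no abelian field. So some automorphism of $\Q(\mu_{Mo\ell^\nu},p^{1/\ell^2})$ inverts $\mu_{Mo}$, fixes $\mu_{\ell^\nu}$ and moves $p^{1/\ell^2}$. By Chebotarev's theorem there is a prime $r\neq p$ with $r\equiv-1\bmod Mo$ and $r\equiv1\bmod\ell^\nu$, modulo which $p$ is not an $\ell^2$-th power. The order of $p$ modulo $r$ is then divisible by $\ell^{\nu-1}$. For large $\nu$, the order of $Q$ is divisible by $\ell^2$. Grouping the terms of \eqref{two} into $Q$-orbits gives $2\bd(s)\in\ell^2\mathcal P$. Since $\mathcal P$ is torsion-free, $\bd(s)\in\ell\mathcal P$.

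4) By 2) and 3), $\theta-\bg(\rho)\in\mathcal P$. Write
\[\theta=\bg(\rho)+\bd(s_1)+\dots+\bd(s_m),\qquad s_j\in S.\]
Let $Q>1$ be a power of $p$ with $Q\equiv1\bmod M$, and solve $(Q-1)s=2\rho$. Then $s\in S$ and $Q(s-\rho)=s+\rho$, so $\bd(s)=0$. We may therefore append any number of copies of $s$ to the list. Append at least two, and enough to make $d=2m+1$ a prime larger than $M$ and $11$. Putting $s_0=0$ and $s_{-j}=-s_j$ gives an admissible datum.
\end{proof}

\section{From Gauss sums to motives}\label{s5}

We now use the rational theory, in the following form.

\begin{thm}[\cite{openai}, \cite{milne99}, \cite{kahn}]\label{rat} Let $X$ be of abelian type over a finite field. For all $n$ and all $\ell\ne p$, rational and numerical equivalence agree on $CH^n(X)\otimes\Q$, and
\[CH^n(X)\otimes\Q_\ell\xrightarrow{\ \sim\ }H^{2n}(\bar X,\Q_\ell(n))^F.\]
\end{thm}

Indeed, the full Tate conjecture for abelian varieties \cite[Th.\ 3.1]{milne26} gives this isomorphism for cycles modulo numerical equivalence \cite[Th.\ 2.9]{tate}. The equality of the two equivalences is then \cite[Th.\ 1]{kahn}. We also use the semisimplicity of $F$ on varieties of abelian type, and Gabber's theorem \cite{gabber} that one integer kills the torsion of $H^*(\bar X,\Z_\ell)$ for all $\ell\ne p$.

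\begin{thm}\label{main} Let $X\in B_\cyc(k)$. There is an integer $N>0$ such that, for all $n$ and all $\ell\ne p$,\\
a) $N\,T^n(X)\subset T^n(X)_\alg$;\\
b) $N$ kills the cokernel of \eqref{star} for all $r$.
\end{thm}

\begin{proof} We may assume that $X$ is equidimensional, and fix $n$.

a) The eigenvalues $\mu$ of $F$ on $H^{2n-1}(\bar X,\Q_\ell(n))$ are Weil numbers of weight $-1$, independent of $\ell$. For each of them, apply Proposition \ref{weil} to $-[\mu]$. We obtain a variety $X_\mu$ and a correspondence $\bp_\mu$ as in \S\ref{s3}, for which the eigenvalue \eqref{eig} is $\mu$ times a root of unity. After enlarging $k$, it equals $\mu$. Let $E$ be a number field containing the rings $R$ attached to all the $X_\mu$.

Inside $CH^{\dim X}(X\times X)\otimes E$, let $\mathcal J$ be the span of the composites $\alpha\circ\bp_\mu\circ\alpha'$. Here $\alpha'$ and $\alpha$ are correspondences from $X$ to $X_\mu$ and back, of the degrees which match $H^{2n-1}(\bar X)$ with the middle cohomology of $\bar X_\mu$. Let $\Pi$ be the K\"unneth projector onto $H^{2n-1}(\bar X)$; it is a rational polynomial in Frobenius, independent of $\ell$ \cite{km}.

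Fix for a moment one prime $\lambda\nmid p$ of $E$. The space $H^{2n-1}(\bar X,E_\lambda(n))$ is a direct sum of Frobenius eigenlines. Each is isomorphic to the line cut out by some $\bp_\mu$. By Theorem \ref{rat} for $X\times X_\mu$, the corresponding inclusions and projections come from correspondences with coefficients in $E_\lambda$. By the same theorem for $X\times X$, we get $\Pi\in\mathcal J\otimes_EE_\lambda$. Hence $\Pi\in\mathcal J$.

Clearing denominators, write $N_1\Pi=\sum_j\alpha_j\circ\bp_{\mu_j}\circ\alpha_j'$, where $\alpha_j$ and $\alpha'_j$ have coefficients in the integers of $E$. Let $N_2$ kill the torsion in the cohomology of $\bar X$, and let $N_3$ be the product of the integers of Theorem \ref{gauss} for the $X_\mu$. Now let $\lambda\nmid p$ be arbitrary. For $x\in T^n(X)$, with coefficients in the integers of $E_\lambda$,
\[N_1N_2N_3\,x=N_2\sum_j\alpha_{j*}\big(N_3\,\bp_{\mu_j}\alpha'_{j*}x\big).\]
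The right side lies in $T^n(X)_\alg$, because correspondences respect the modules $T_\alg$. The same inclusion follows with coefficients $\Z_\ell$.

b) We return to the original field $k$. By a) and \eqref{hs}, it remains to bound the exponent of the cokernel of
\[CH^n(X_{k_r})\otimes\Z_\ell\to H^{2n}(\bar X,\Z_\ell(n))^{F^r}.\]
Let $r_0$ be a common multiple of the orders of those eigenvalues of $F$ on $H^{2n}(\bar X,\Q_\ell(n))$ which are roots of unity. Rationally, $F^r$ and $F^{\gcd(r,r_0)}$ have the same invariants.

For each divisor $r'$ of $r_0$, choose cycles $z_a$ forming a basis of $CH^n(X_{k_{r'}})\otimes\Q$. By Theorem \ref{rat}, there are cycles $z'_b$ of complementary dimension with $\delta=\det(z_a\cdot z'_b)\ne0$. Suppose $\gcd(r,r_0)=r'$, and let $x\in H^{2n}(\bar X,\Z_\ell(n))^{F^r}$. Then $x$ is rationally a combination of the $z_a$, and it pairs integrally with the $z'_b$. So $N_2\delta x$ is a $\Z_\ell$-combination of the $z_a$. Only finitely many integers $\delta$ occur.
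\end{proof}

\section{Applications}\label{s6}

Let $X\in B_\cyc(k)$, let $\ell\ne p$, and take $\sO=\Z_\ell$. By Theorem \ref{rat}, an element of $CH^n(X_{k_r})\otimes\Z_\ell$ whose class is torsion is itself torsion. So it lies in the $\ell$-primary subgroup $CH^n(X_{k_r})\{\ell\}$. Theorem \ref{main} therefore gives
\begin{equation}\label{tors}
N\cdot H^{2n}(X_{k_r},\Z_\ell(n))_{\mathrm{tors}}\subset\cl\big(CH^n(X_{k_r})\{\ell\}\big).
\end{equation}

Put $T=T^n(X)$. The maps $x\mapsto(F^r-1)^{-1}x$ identify $\varinjlim_rT/(F^r-1)T$ with $T\otimes\Q_\ell/\Z_\ell$. The Abel--Jacobi map on $CH^n(\bar X)_{\hom}$ is the limit of the maps defined by \eqref{hs}.

\begin{cor}\label{cAJ} The Abel--Jacobi map $CH^n(\bar X)_{\hom}\to T\otimes\Q_\ell/\Z_\ell$ is surjective.
\end{cor}

\begin{proof} By \eqref{tors} its cokernel is killed by $N$, and its target is divisible.
\end{proof}

\begin{cor}\label{cGriff} a) Let $t$ be the number of eigenvalues of $F$ on $H^{2n-1}(\bar X,\Q_\ell)$, counted with multiplicity, which are not divisible by $q^{n-1}$. The Griffiths group of $\bar X$ in codimension $n$ surjects onto $(\Q_\ell/\Z_\ell)^t$.\\
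b) Let $X=E^{2n-1}$, with $E$ an ordinary elliptic curve and $n\ge2$. Divide $CH^n(\bar X)_{\hom}$ by the images under correspondences of all homologically trivial cycles of codimension $<n$, or of dimension $<n-1$, on smooth projective $\bar k$-varieties. The quotient surjects onto $(\Q_\ell/\Z_\ell)^2$.
\end{cor}

\begin{proof} Let $V_j\subset T\otimes\Q$ be the largest $F$-stable subspace on which the eigenvalues of $q^jF$ are algebraic integers. For any smooth projective $Y$, correspondences send $T^i(Y)\otimes\Q$ into $V_i$. By hard Lefschetz they also send it into $V_{\dim Y-i+1}$.

Hence the Abel--Jacobi invariants of algebraically trivial cycles lie in the image of $V_1$, which has codimension $t$. The invariants of the cycles in b) lie in the image of $V_{n-1}$.

Let $\alpha,\bar\alpha$ be the eigenvalues on $H^1(\bar E)$. The eigenvalues on $H^{2n-1}(\bar E^g)$ are the $\alpha^a\bar\alpha^b$ with $a+b=2n-1$, with multiplicity $\binom ga\binom gb$. Such a number is divisible by $q^j$ exactly when $\min(a,b)\ge j$. So $V_{n-1}$ has codimension $2$ in case b). Both assertions now follow from Corollary \ref{cAJ}. The same count gives the value of $t$ in Corollary \ref{C2}.
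\end{proof}

\begin{cor}\label{cmot} If $H^*(\bar X,\Z_\ell)$ is torsion-free, then
\[H^i(\bar X,\Q_\ell/\Z_\ell(n))\to H^i_\et(\bar X,\Q_\ell/\Z_\ell(n))\]
is surjective for $i<2n$. Every \'etale class of degree $i>0$ with coefficients $\Q_\ell/\Z_\ell$ is supported in codimension $\lfloor(i-1)/2\rfloor$.
\end{cor}

\begin{proof} We use the compatibility of this map with Bocksteins, products and projective push-forward \cite{gl}. First let $i=2n-1$. By weights, $H^{2n-1}(X_{k_r},\Q_\ell(n))=0$. So the Bockstein identifies $H_\et^{2n-1}(X_{k_r},\Q_\ell/\Z_\ell(n))$ with the torsion subgroup of $H^{2n}(X_{k_r},\Z_\ell(n))$. The motivic Bockstein has image $CH^n(X_{k_r})\{\ell\}$. By \eqref{tors}, $N$ kills the cokernel of our map over each $k_r$, hence over $\bar k$. The target over $\bar k$ is divisible, so the map is surjective.

For smaller $i$ we use descending induction, for all such $X$ at once. Take an elliptic curve $E$ and classes $a\in H^1(\bar E,\Z_\ell)$, $a'\in H^1(\bar E,\Z_\ell(1))$ with $\langle a,a'\rangle=1$. Modulo every power of $\ell$, the class $a'$ is motivic. Let $x$ be an \'etale class of degree $i$ and twist $n$ on $\bar X$. By induction, $x\times a$ lifts to motivic cohomology on $\bar X\times\bar E$. Multiplying the lift by $a'$ and pushing forward to $\bar X$ gives a lift of $\pm x$.

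Finally, a motivic class of degree $i$ and weight $n$ is supported in codimension $i-n$. Take $n=\lfloor i/2\rfloor+1$.
\end{proof}

\section{Prospects}\label{s7}

Our results concern the cokernel of \eqref{star} only. They say nothing about its kernel, or about $\ell=p$. In particular, we do not settle the finite generation of $CH^n(X)$ for $n\ge3$, discussed at the end of \cite[\S 4]{kahn}.

We do not know whether one can take $N=1$ for products of elliptic curves. Our $N$ involves the denominators of the correspondences supplied by Theorem \ref{rat}, over which we have no control.

The hypothesis on the eigenvalues is used only to compare $X$ with products of Gauss sums. Proposition \ref{crit} has no such restriction. To treat all abelian varieties in the same way, one would need an algebraic tensor of odd degree for suitable pencils on arbitrary products of curves.

\appendix

\section{A lemma on linear groups}

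Let $K$ be a field, $\Gamma$ a group and $\Gamma'$ a subgroup of index $1$ or $2$. Let $V$ be a $K\Gamma'$-module of prime dimension $d=2m+1\ge11$, and $\VV$ the induced $\Gamma$-module. Let $\beta$ be a nondegenerate invariant bilinear form on $\VV$, for which $V$ is isotropic if the index is $2$. Let $c:\Gamma\to\VV$ be a cocycle. We assume statements (i)--(iv) of Lemma \ref{hyp}, with $\Gamma'$ in place of $\pi_1(\bar B')$.

Given a nonzero alternating tensor $\epsilon_0\in V^{\otimes d}$, put $\epsilon_1=\sum_{\Gamma/\Gamma'}\gamma\epsilon_0$. For $g\in GL(\VV)$, let $\zeta(g)\in\VV$ be the contraction \eqref{contr} of $\epsilon_1$ with respect to $\beta$.

\begin{lemma}\label{lin} Suppose that $K$ has characteristic $0$.\\
a) Every tensor in $V^{\otimes d}$ fixed by a subgroup of finite index of $\Gamma'$ is alternating.\\
b) There is $\gamma\in\Gamma$ with $\beta(c(\gamma),\zeta(\gamma))\ne0$.
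\end{lemma}

\begin{proof} We may assume $K$ algebraically closed. Let $G$ be the Zariski closure of the image of $\Gamma$ in $GL(\VV)$. It is reductive, by (i). If the index is $2$, then $\beta$ identifies the second summand of $\VV$ with the dual of $V$. So in both cases $G^0$ acts faithfully on $V$.

a) By Clifford's theorem, the irreducible constituents of $V$ under $G^0$ have the same dimension, which is $1$ or $d$. By (iii), $G^0$ is not a torus, so it acts irreducibly. By (ii), it is semisimple.

A theorem of Gabber \cite[Th.\ 1.6]{esde} lists the connected semisimple irreducible subgroups of $SL_d$ for $d$ prime, $d\ne7$. They are $SL_d$, $SO_d$ and the image of $SL_2$ under $\mathrm{Sym}^{d-1}$. In the last group every nontrivial unipotent has a single Jordan block, which (iii) excludes. For $SL_d$, and for $SO_d$ with $d$ odd, classical invariant theory shows that the invariants in $V^{\otimes d}$ are the multiples of the determinant.

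b) We first show that $\zeta$ is not identically zero on $G$. Take $g=1$ if the index is $1$. Otherwise take $g\in G$ exchanging the two summands of $\VV$. The form $b(x,y)=\beta(x,gy)$ is nondegenerate on $V$. For $h\in G^0$, the $V$-component of $\zeta(gh)$ is the contraction of $\epsilon_0$ with $m$ copies of $b_h(x,y)=b(x,hy)$. It is nonzero exactly when the antisymmetric part of $b_h$ has rank $2m$.

If $G^0=SL_d$, every nondegenerate form is proportional to some $b_h$, so a suitable $h$ exists. If $G^0=SO_d$, all automorphisms of $G^0$ are inner, so we may choose $g$ to centralize $G^0$. Then $b$ is the invariant symmetric form, up to a scalar. The antisymmetric part of $b_h$ is $\frac12b(x,(h-h^{-1})y)$, which has rank $2m$ for general $h$ in a maximal torus.

Now let $\tilde G$ be the Zariski closure of the image of $\gamma\mapsto(c(\gamma),\gamma)$ in $\VV\rtimes G$. The intersection $\tilde G\cap\VV$ is a $G$-stable subspace, hence $0$ or $\VV$. If it were $0$, then $c$ would come from an algebraic cocycle of the reductive group $G$ and would be a coboundary. So $\tilde G=\VV\rtimes G$. The regular function $(x,g)\mapsto\beta(x,\zeta(g))$ is not identically zero on this group. It is therefore nonzero at the image of some $\gamma$.
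\end{proof}

\begin{cor}\label{modl} Assertion b) remains true if the characteristic of $K$ exceeds a bound depending only on $d$.
\end{cor}

\begin{proof} Otherwise take an ultraproduct of counterexamples whose characteristics tend to infinity, forming the ultraproduct of the groups as well as of the fields and modules. The resulting field has characteristic $0$. The hypotheses and the negation of b) are first-order statements; for absolute irreducibility, use Burnside's criterion that $(\dim)^2$ group elements span the endomorphism algebra. They therefore hold in the ultraproduct, contradicting Lemma \ref{lin}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{be} S. Bloch, H. Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. 304 (1996), 303--314.
\bibitem{deligne} P. Deligne, \emph{Applications de la formule des traces aux sommes trigonom\'etriques}, in SGA $4\frac12$, Lecture Notes in Math. 569, Springer, 1977.
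\bibitem{gabber} O. Gabber, \emph{Sur la torsion dans la cohomologie $l$-adique d'une vari\'et\'e}, C. R. Acad. Sci. Paris 297 (1983), 179--182.
\bibitem{gl} T. Geisser, M. Levine, \emph{The Bloch--Kato conjecture and a theorem of Suslin--Voevodsky}, J. reine angew. Math. 530 (2001), 55--103.
\bibitem{hny} J. Heinloth, B. C. Ng\^o, Z. Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013), 241--310.
\bibitem{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996), 51--93.
\bibitem{kahn} B. Kahn, \emph{\'Equivalence rationnelle, \'equivalence num\'erique et produits de courbes elliptiques sur un corps fini}, arXiv preprint, 2002; expanded version in Ann. Sci. \'Ec. Norm. Sup. 36 (2003), 977--1002.
\bibitem{ks} T. Katsura, T. Shioda, \emph{On Fermat varieties}, T\^ohoku Math. J. 31 (1979), 97--115.
\bibitem{gkm} N. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies 116, Princeton, 1988.
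\bibitem{esde} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton, 1990.
\bibitem{km} N. Katz, W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974), 73--77.
\bibitem{margulis} G. A. Margulis, \emph{Free completely discontinuous groups of affine transformations}, Dokl. Akad. Nauk SSSR 272 (1983), 785--788.
\bibitem{milne99} J. S. Milne, \emph{Lefschetz motives and the Tate conjecture}, Compositio Math. 117 (1999), 45--76.
\bibitem{milne26} J. S. Milne, \emph{On the Hodge, Tate, and standard conjectures for abelian varieties}, arXiv:2612.32557.
\bibitem{openai} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint, 2026, github.com/openai/math.
\bibitem{oy} N. Otsubo, T. Yamazaki, \emph{Motivic Gauss and Jacobi sums}, arXiv:2402.06072.
\bibitem{ss} F. Scavia, F. Suzuki, \emph{Vanishing of degree $3$ unramified cohomology over finite fields}, arXiv:2609.36188.
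\bibitem{schoen95} C. Schoen, \emph{On the computation of the cycle class map for nullhomologous cycles over the algebraic closure of a finite field}, Ann. Sci. \'Ec. Norm. Sup. 28 (1995), 1--50.
\bibitem{schoen98} C. Schoen, \emph{An integral analog of the Tate conjecture for one-dimensional cycles on varieties over finite fields}, Math. Ann. 311 (1998), 493--500.
\bibitem{schoen99} C. Schoen, \emph{On the image of the $l$-adic Abel--Jacobi map for a variety over the algebraic closure of a finite field}, J. Amer. Math. Soc. 12 (1999), 795--838.
\bibitem{soule} C. Soul\'e, \emph{Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini}, Math. Ann. 268 (1984), 317--345.
\bibitem{spiess} M. Spie\ss, \emph{Proof of the Tate conjecture for products of elliptic curves over finite fields}, Math. Ann. 314 (1999), 285--290.
\bibitem{tate} J. Tate, \emph{Conjectures on algebraic cycles in $l$-adic cohomology}, in Motives, Proc. Sympos. Pure Math. 55.1, AMS, 1994, 71--83.
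\bibitem{xz} L. Xiao, X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\end{thebibliography}

\end{document}
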